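# The Mustață–Takagi–Watanabe conjecture in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ideal in two variables, we prove that the F-pure threshold of its reduction modulo $p$ equals its log canonical threshold for a set of primes of positive lower density. More generally, every two-dimensional log canonical germ $(X,\Delta)$, and every non-exceptional three-dimensional one, is of dense sharply F-pure type. The main ingredient is an arithmetic theorem proved by a transcendence argument. It says that an entry of the Hasse–Witt matrix of a $g$-dimensional abelian variety over a number field is nonzero for a set of primes of lower density at least $1/(2g)$, unless an abelian subvariety forces it to vanish. This bound is optimal.

## 1. Introduction

Let $0\ne\mathfrak a\subseteq(x_1,\dots,x_n)\subset\mathbb Z[x_1,\dots,x_n]$ be an ideal, and let $\mathfrak a_p$ be its reduction modulo $p$, localized at the origin. By Hara and Yoshida [HY], $\operatorname{fpt}(\mathfrak a_p)\le\operatorname{lct}_0(\mathfrak a)$ for $p\gg0$, with equality in the limit.

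**Conjecture** [MTW, Conjecture 3.6]. *There are infinitely many primes $p$ with $\operatorname{fpt}(\mathfrak a_p)=\operatorname{lct}_0(\mathfrak a)$.*

This is the basic case of the conjecture that log canonical (lc) pairs are of dense F-pure type.

### Previous results

- Shibuta and Takagi [ST] proved the conjecture for complete intersection binomial ideals containing no monomials, and for space monomial curves.
- Hernández [He] proved it for polynomials with very general coefficients, and for those satisfying a combinatorial nondegeneracy condition.
- In two variables, Svoray [Sv] recently proved it for analytically irreducible curves. It remained open for unions of lines through the origin; see [HT, Pa].
- Without a boundary, lc singularities are known to be of dense F-pure type in dimension two [MeS, Ha], and at isolated non-klt points in dimension three [FT].

The general statement follows from the weak ordinarity conjecture [MS, Ta2]. That conjecture is open even for curves. Infinitely many ordinary primes are known for abelian varieties of dimension at most two [Og] and for special classes in higher dimension, such as those in [CLMPT].

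### Results

For a set $\mathcal S$ of primes of a number field $K$, put
$$\delta_K(\mathcal S)=\liminf_{X\to\infty}\frac1{[K:\mathbb Q]\log X}\sum_{\mathfrak p\in\mathcal S,\ p\le X}\frac{\log N\mathfrak p}{p},$$
where $p$ is the residue characteristic of $\mathfrak p$. We say that $\mathcal S$ has *positive lower density* if $\delta_K(\mathcal S)>0$. In that case the rational primes below $\mathcal S$ also have positive lower density.

**Theorem A.** *Let $\mathfrak a$ be as above.*

1. *If $n=2$, then $\operatorname{fpt}(\mathfrak a_p)=\operatorname{lct}_0(\mathfrak a)$ for a set of primes of positive lower density.*
2. *The same holds for $n=3$, except possibly when $\operatorname{lct}_0(\mathfrak a)$ is computed by exactly one divisor over $\mathbb A^3_{\overline{\mathbb Q}}$ and the center of that divisor is the origin.*
3. *If $n=2$, then each jumping number of $\mathfrak a$ at the origin is an F-jumping number of $\mathfrak a_p$ for a set of primes of positive lower density.*

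A *pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier. In characteristic $p$, it is *sharply F-pure* at a point $o$ if, for some $e\geq 1$, the map $\mathcal O_X\to F^e_*\mathcal O_X(\lceil(p^e-1)\Delta\rceil)$ splits at $o$. In characteristic zero, it is of *dense sharply F-pure type* at $o$ if, in a model over a finitely generated $\mathbb Z$-algebra, this holds for the fibers over a Zariski dense set of closed points.

An *lc place* is a divisor over $X$ of log discrepancy zero. We call an lc pair *exceptional* at $o$ if exactly one lc place has center containing $o$, and this center is $\{o\}$.

**Theorem B.** *Let $(X,\Delta)$ be an lc pair over an algebraically closed field of characteristic zero, and let $o\in X$ be a closed point. The pair is of dense sharply F-pure type at $o$ in each of the following cases:*

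1. *$\dim X=2$;*
2. *$\dim X=3$ and the pair is not exceptional at $o$;*
3. *$\dim X=3$ and $\Delta=0$.*

Case 3 uses [FT] for the exceptional points. Proposition 4.2 gives a criterion valid in every dimension.

Now let $A$ be an abelian variety of dimension $g$ over a number field $K$. Let $\omega\in H^0(A,\Omega^1)$ and $v\in\operatorname{Lie}A$, and write $C$ for the Cartier operator. The set
$$\mathcal S(\omega,v)=\{\mathfrak p:\langle C\omega_{\mathfrak p},v_{\mathfrak p}\rangle\ne0\}$$
is well defined up to finitely many primes. It is finite if some abelian subvariety $B\subseteq A$ satisfies $v\in\operatorname{Lie}B$ and $\omega|_B=0$.

**Theorem C.** *If there is no such $B$, then $\delta_K(\mathcal S(\omega,v))\ge 1/(2g)$.*

The constant is optimal. Let $2g+1$ be prime, and let $A$ be the Jacobian of $y^2=x^{2g+1}+1$. Take $\omega=dx/y$, and let $v$ be dual to $\omega$ in the basis $x^{i-1}dx/y$. Then $\langle C\omega_p,v_p\rangle$ is the coefficient of $x^{p-1}$ in $(x^{2g+1}+1)^{(p-1)/2}$. It is nonzero exactly when $p\equiv1\pmod{2g+1}$.

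We do not prove that $A$ has infinitely many ordinary primes. We also do not treat several points or several jumping numbers simultaneously, and the conjecture remains open in general for $n\ge3$.

### The method

Consider a squarefree binary form $f$ of degree $d\ge3$, so that $\operatorname{lct}_0(f)=2/d$. We want infinitely many $p\equiv1\pmod d$ for which the coefficient of $(x_1x_2)^{p-1}$ in $f^{2(p-1)/d}$ is prime to $p$. This coefficient is one entry of the Hasse–Witt matrix of a curve of genus $(d-1)(d-2)/2$.

The algebraization theorems of the Chudnovskys [CC] and Bost [Bo], and their density refinements (see [Tan]), concern subspaces of a Lie algebra that are closed under $p$-th powers. The vanishing of one matrix entry does not provide such a subspace.

We follow their strategy, using an interpolation determinant in the style of M. Laurent and a zero estimate modeled on Philippon's [Ph]. The new point is to use jets that are $M$ times longer in the direction $v$ than in the other directions. At primes where $\langle C\omega,v\rangle=0$, this divides the logarithmic bound for the denominators by $M$. The archimedean bound is unaffected. We then let $M\to\infty$.

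## 2. A weighted zero estimate

In this section $A$ is a complex abelian variety of dimension $g\geq 1$, and $\omega$ is an invariant $1$-form satisfying:

**(H)** $\omega$ is nonzero on every nonzero abelian subvariety of $A$.

Fix a basis $v_1,\dots,v_g$ of $\operatorname{Lie}A$, with dual coordinates $z_1,\dots,z_g$. Via the exponential map, these are local analytic coordinates at $0\in A$. Put
$$\ell(z)=\sum_i\langle\omega,v_i\rangle z_i,\qquad\text{so that}\quad d\ell=\omega.$$

Fix a very ample line bundle $L$ and sections $s_0,\dots,s_g$ with $s_0(0)\neq0$ and
$$y_i:=s_i/s_0=z_i+(\text{terms of degree}\ge2).$$
Represent $s_i$ by an entire theta function $\theta_i(z)$, normalized so that $\theta_0(0)=1$. The factors of automorphy are exponentials of affine functions of $z$, and $\log|\theta_i(z)|\le O(1+|z|^2)$.

For an integer $M\ge1$, define the *weight* of $\alpha\in\mathbb N^g$, and of the monomial $z^\alpha$, by
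$$w(\alpha)=\alpha_1/M+\alpha_2+\dots+\alpha_g.$$
Put $c_1=(g+1)!\,(L^g)$ and $c_0=(g+4)c_1$. These constants do not depend on $M$.

**Proposition 2.1.** *Let $M,W,D$ be positive integers with $2D\le W$ and $D^g\le2^gMW^{g-1}$. Let $P\in\mathbb C[x,Y_1,\dots,Y_g]$ be nonzero, of degree $<W$ in $x$ and of total degree $\le D$ in the $Y_i$. Then $P(\ell,y)\in\mathbb C[[z]]$ has a nonzero term of weight at most $c_0W$.*

*Proof.* Let $V=\mathbb A^1\times\{s_0\ne0\}\subset\mathbb P^1\times A$. The $y_i$ are algebraically independent, so $f=P(x,y)$ is a nonzero regular function on $V$. The commuting vector fields
$$\partial_i=v_i+\langle\omega,v_i\rangle\,\partial/\partial x$$
span the kernel of $dx-\omega$ at every point. Let $I_j\subset\mathcal O(V)$ be the ideal generated by the $\partial^\alpha f$ with $|\alpha|\le j$.

*Step 1: $I_j$ is generated by sections of $H=\mathcal O(W)\boxtimes L^{2D}$.* Put $G(x,z)=\theta_0(z)^Df(x,z)$ and
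$$G_\alpha(x,z)=\partial_u^\alpha\big[G(x+\ell(u),z+u)\,\theta_0(z-u)^D\big]_{u=0}.$$
The product of the factors of automorphy at $z+u$ and $z-u$ is the square of the factor at $z$. Hence $G_\alpha$ is a global section of $H$.

The $u$-derivatives at $u=0$ of $\big(\theta_0(z+u)\theta_0(z-u)/\theta_0(z)^2\big)^D$ are regular functions on $V$. By the Leibniz rule, $G_\alpha/\theta_0^{2D}$ is therefore $\partial^\alpha f$ plus an $\mathcal O(V)$-linear combination of derivatives of $f$ of lower order. This proves the claim.

*Step 2: a Bézout bound.* Let $Y$ be an irreducible component of the zero set of $I_j$, of codimension $k$. We claim that
$$\operatorname{length}(\mathcal O_{V,Y}/I_j)\le(g+1)(L^g)\,W(2D)^{k-1}.\tag{1}$$
Take $k$ general linear combinations of the sections in Step 1. They form a system of parameters of the regular local ring $\mathcal O_{V,Y}$. Their intersection multiplicity along $Y$ is their colength, so it is at least the left side of (1). Since $H$ is very ample, the refined Bézout theorem [Fu, §12.3] gives
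$$\operatorname{length}(\mathcal O_{V,Y}/I_j)\cdot\deg_H\overline Y\le(H^{g+1})=(g+1)(L^g)\,W(2D)^g.$$
Since $W\ge2D$, we have $\deg_H\overline Y\ge(2D)^{g+1-k}$, and (1) follows.

*Step 3: for $S=c_1W$, the zero set of $I_{gS}$ is finite.* First we show that $dx-\omega$ does not restrict to zero on any subvariety $Y\subset V$ of positive dimension. Suppose it does. On a smooth projective model of $Y$ mapping to $A$, the differential $dx=\omega$ is regular. So $x$ is constant and $\omega|_Y=0$. Let $B\ne0$ be the abelian subvariety generated by differences of points of $Y$. Pulling back by a dominant sum-of-differences map $Y^{2r}\to B$ shows that $\omega|_B=0$, contrary to (H).

It follows that the $\partial_i$ span the normal space of such a $Y$ at a general point.

We now prove by induction that the zero set of $I_{jS}$ has codimension at least $j+1$, for $0\le j\le g$. This is clear for $j=0$. Suppose it holds for $k-1$ and fails for $k$, where $1\le k\le g$. Then the zero sets of $I_{(k-1)S}$ and $I_{kS}$ have a common component $Y$ of codimension $k$, and $\dim Y>0$.

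If $h\in I_{(k-1)S}$, then $\partial^\beta h$ vanishes on $Y$ for all $|\beta|\le S$. The $\partial_i$ span the normal space, so $h\in\mathfrak m_Y^{S+1}$. Hence
$$\operatorname{length}(\mathcal O_{V,Y}/I_{(k-1)S})\ge\binom{S+k}{k}>\frac{S^k}{k!}\ge(g+1)(L^g)W^k.$$
This contradicts (1).

*Step 4: conclusion.* Suppose that every term of $P(\ell,y)$ has weight at least $gS+\rho$, where $\rho>0$. Let $J_\rho\subset\mathbb C[[z]]$ be the ideal of series all of whose terms have weight at least $\rho$.

Substituting $x=\ell(z)$ turns $\partial_i$ into $\partial/\partial z_i$, which lowers weights by at most $1$. So this substitution induces a surjection
$$\mathcal O_{V,(0,0)}/I_{gS}\longrightarrow\mathbb C[[z]]/J_\rho.$$
The target has dimension $\#\{\alpha:w(\alpha)<\rho\}\ge M\rho^g/g!$. By Step 3, we may apply (1) with $k=g+1$, which gives
$$M\rho^g\le c_1W(2D)^g\le4^gc_1MW^g.$$
Thus $\rho\le4c_1W$, and the proposition follows. ∎

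## 3. Proof of Theorem C

Put $d=[K:\mathbb Q]$ and $\mathcal S=\mathcal S(\omega,v)$.

There is a largest abelian subvariety of $A_{\overline K}$ on which $\omega$ vanishes, and it is defined over $K$. The form $\omega$ descends to the quotient by it, and the image of $v$ is nonzero by hypothesis. The Cartier operator commutes with pullback, so passing to the quotient changes $\mathcal S$ by only finitely many primes. It does not increase $g$. We may therefore assume (H) and $v\neq0$.

Choose the data of §2 over $K$, with $v_1=v$. The $z_i$ and $\ell$ are then elements of $\widehat{\mathcal O}_{A,0}=K[[y_1,\dots,y_g]]$, namely formal integrals of invariant forms.

### 3.1. The determinant

Fix $M\ge1$. Let $t_i\in K[y]$ be the truncation of the series $z_i(y)$ to degree at most $M$. The $t_i$ are algebraic local coordinates at $0$, and
$$t_i=z_i+(\text{terms of degree}>M).$$
A monomial of degree $>M$ has weight $>1$. Hence
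$$t^\alpha=z^\alpha+(\text{terms of weight}>w(\alpha)).\tag{2}$$

Let $W$ be a large integer and put $D=\lceil(MW^{g-1})^{1/g}\rceil$. The hypotheses of Proposition 2.1 then hold. Below, the constants in $O_M(\cdot)$ may depend on $M$ and on the fixed data, but not on $W$.

Let $F_1,\dots,F_N\in K[[t]]$ be the series
$$\ell^ay^\beta,\qquad 0\le a<W,\quad|\beta|\le D.$$
Thus $N=W\binom{D+g}{g}\ge MW^g/g!$.

Order $\mathbb N^g$ by weight, breaking ties arbitrarily. The *leading exponent* of a nonzero series is the least exponent occurring in it. By Proposition 2.1 and (2), the $F_j$ are linearly independent, and the leading exponents of the nonzero elements of their span form a set $\mathcal A$ with
$$\#\mathcal A=N,\qquad w(\alpha)\le c_0W\quad(\alpha\in\mathcal A).$$
Writing $[t^\alpha]F$ for the coefficient of $t^\alpha$ in $F$, we obtain
$$\mathcal D=\det\big([t^\alpha]F_j\big)_{\alpha\in\mathcal A,\ 1\le j\le N}\in K^\times.$$

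Put $T=\sum_{\alpha\in\mathcal A}|\alpha|$. There is a constant $c_2>0$, independent of $M$, such that for large $W$
$$c_2MWN\le T\le c_0MWN.\tag{3}$$
The upper bound holds because $|\alpha|\le Mw(\alpha)$. For the lower bound, note that $(\alpha_2,\dots,\alpha_g)$ takes at most $Q=(2c_0W)^{g-1}$ values on $\mathcal A$. A fiber with $r$ elements contributes at least $r(r-1)/2$ to $\sum\alpha_1$. By Cauchy–Schwarz, $T\ge\frac N2(\frac NQ-1)$. Finally, $N/Q\ge MW/(g!\,(2c_0)^{g-1})$.

### 3.2. Archimedean places

**Lemma 3.1.** *For every embedding $\iota:K\to\mathbb C$,*
$$\log|\iota\mathcal D|\le-\frac{T-NW}{2g}\log W+O_M(NW).$$

*Proof.* Use the theta functions attached to $\iota$. By (2), the linear map $F\mapsto\theta_0(z)^DF(t(z))$ preserves leading exponents and leading coefficients. For an echelon basis of the span of the $F_j$, the coefficient matrices indexed by $\mathcal A$ are thus unitriangular both before and after applying this map. Therefore
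$$\iota\mathcal D=\det\big([z^\alpha]\,\theta_0^DF_j\big).$$

Each function $\theta_0^DF_j=\ell^a\theta_0^{D-|\beta|}\prod_i\theta_i^{\beta_i}$ is entire. Put $R=(W/D)^{1/2}\geq 1$. On the polydisc of radius $R$, this function is bounded by
$$R^We^{O(W+DR^2)}=R^We^{O(W)}.$$
By Cauchy's inequality, the entries in row $\alpha$ have absolute value at most $R^{W-|\alpha|}e^{O(W)}$. So
$$\log|\iota\mathcal D|\le\log N!+(NW-T)\log R+O(NW).$$
Now use $\log R=\frac1{2g}\log W+O_M(1)$, $\log N=O_M(\log W)$ and (3). ∎

### 3.3. Finite places

Call $\mathfrak p$ *good* if the following hold:

- $\mathfrak p$ is unramified over $\mathbb Q$, and $p\ge2M$;
- $A$ has good reduction at $\mathfrak p$;
- the $v_i$ form an integral basis of the Lie algebra, and $\omega$ is integral;
- both $y$ and $t$ are coordinate systems on the formal group over the valuation ring $\mathcal O_{\mathfrak p}$.

The primes that are not good form a finite set, which depends on $M$ but not on $W$. Write $\ell=\sum_{\gamma\ne0}\ell_\gamma t^\gamma$.

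**Lemma 3.2.** *Let $\mathfrak p$ be good. Then $\operatorname{ord}_{\mathfrak p}\ell_\gamma\ge-|\gamma|/p$ for all $\gamma$. If $\mathfrak p\notin\mathcal S$, then $\operatorname{ord}_{\mathfrak p}\ell_\gamma\ge-w(\gamma)/p$ for all $\gamma$.*

*Proof.* Let $p^e$ be the largest power of $p$ dividing all the $\gamma_i$. Since $d\ell=\omega$ is integral, so is each $\gamma_i\ell_\gamma$. Hence $\operatorname{ord}_{\mathfrak p}\ell_\gamma\ge-e$. The first assertion follows from $|\gamma|\ge p^e\ge ep$.

The second assertion follows in the same way whenever $w(\gamma)\ge ep$. This inequality holds in each of the following cases:

- $e=0$;
- some $\gamma_i$ with $i\ge2$ is nonzero, since then $w(\gamma)\ge p^e$;
- $e\ge2$, since then $w(\gamma)\ge p^e/M\ge ep$, using $p\ge2M$;
- $e=1$ and $\gamma_1\ge Mp$.

It remains to treat $\gamma=(kp,0,\dots,0)$ with $1\le k<M$. We show that $\ell_\gamma$ is integral.

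Restrict to the formal curve $t_2=\dots=t_g=0$, and write $\ell_n=\ell_{(n,0,\dots,0)}$. On this curve $\omega=\sum n\ell_nt_1^{n-1}dt_1$. Therefore, on its reduction,
$$C\omega_{\mathfrak p}=\sum_{k\ge1}\big(kp\,\ell_{kp}\bmod\mathfrak p\big)^{1/p}\,t_1^{k-1}dt_1.$$

On the other hand, $C\omega_{\mathfrak p}$ is a global $1$-form on $A_{\mathfrak p}$. It is thus a linear combination of the reductions of the invariant forms $dz_i$. The coefficient of $dz_1$ is $\langle C\omega_{\mathfrak p},v_{\mathfrak p}\rangle=0$. For $i\ge2$, the restriction of $dz_i$ to our curve is divisible by $t_1^M$, by the choice of $t_i$.

Hence $kp\,\ell_{kp}\equiv0\pmod{\mathfrak p}$ for $k\le M$. Since $\operatorname{ord}_{\mathfrak p}(kp)=1$, the coefficient $\ell_{kp}$ is integral. ∎

Each of the two bounds in Lemma 3.2 defines a ring of power series containing $\mathcal O_{\mathfrak p}[[t]]$. So the $F_j$ satisfy the same bounds as $\ell$. Expanding the determinant, we find for good $\mathfrak p$ that
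$$-\operatorname{ord}_{\mathfrak p}\mathcal D\le\begin{cases}T/p&\text{always},\\ c_0WN/p&\text{if }\mathfrak p\notin\mathcal S,\\ 0&\text{if }p>c_0MW.\end{cases}\tag{4}$$
In the last case every entry has order $>-1$, and so is integral.

Now let $\mathfrak p$ be one of the finitely many other primes. The $y_i(t)$ and the partial derivatives of $\ell(t)$ are algebraic power series. By Eisenstein's theorem they have positive $\mathfrak p$-adic radius of convergence, and hence so does $\ell$.

Since $\ell$ and the $y_i$ have no constant term, there is a constant $b$, independent of $W$, such that their $t^\gamma$-coefficients have order at least $-b|\gamma|$. This bound passes to products. Thus $-\operatorname{ord}_{\mathfrak p}\mathcal D\le bT=O_M(NW)$.

### 3.4. The product formula

Put $s(X)=\sum_{\mathfrak p\in\mathcal S,\,p\le X}(\log N\mathfrak p)/p$. We have $\sum_{\mathfrak p\mid p}\log N\mathfrak p\le d\log p$, and Mertens' estimate gives $\sum_{p\le X}(\log p)/p=\log X+O(1)$. In particular, $s(c_0MW)=s(W)+O_M(1)$.

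The product formula reads
$$0=\sum_\iota\log|\iota\mathcal D|-\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(\mathcal D)\log N\mathfrak p.$$
Inserting Lemma 3.1, the bounds (4), and the bound at the remaining primes, we get
$$0\le-\frac{d(T-NW)}{2g}\log W+T\,s(W)+d\,c_0NW\log W+O_M(NW).$$
Divide by $dT\log W$ and use (3):
$$\frac{s(W)}{d\log W}\ge\frac1{2g}-\frac{c_0+1}{c_2M}-O_M\Big(\frac1{\log W}\Big).$$
Let $W\to\infty$ and then $M\to\infty$. This proves Theorem C. ∎

### 3.5. Primes of degree one

The density $\delta_K$ gives positive weight to primes of higher degree. We remove them by applying Theorem C to a power of $A$.

**Corollary 3.3.** *If $\langle\omega,v\rangle\ne0$, then the primes of degree one in $\mathcal S(\omega,v)$ form a set with $\delta_K\ge1/(2gd)$.*

*In particular, let $\eta\neq0$ be a regular $1$-form on a smooth projective geometrically connected curve over $K$. Then $C\eta_{\mathfrak p}\ne0$ for a set of primes of degree one of positive lower density.*

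*Proof.* Write $K=\mathbb Q(\xi)$ with $\xi$ integral. Let $P$ be its minimal polynomial, and put
$$Q(X)=P(X)/(X-\xi)=\sum_{j=0}^{d-1}q_jX^j.$$
On $A^d$ take
$$\omega'=\sum_jq_j\operatorname{pr}_j^*\omega,\qquad v'=(v,\xi v,\dots,\xi^{d-1}v).$$
Then $\langle\omega',v'\rangle=P'(\xi)\langle\omega,v\rangle\ne0$. So Theorem C gives $\delta_K(\mathcal S(\omega',v'))\ge1/(2gd)$.

Since $C$ is $p^{-1}$-linear,
$$\langle C\omega'_{\mathfrak p},v'_{\mathfrak p}\rangle^p=Q(\xi^p)\,\langle C\omega_{\mathfrak p},v_{\mathfrak p}\rangle^p.$$
Modulo $\mathfrak p$, the element $\xi^p$ is a root of $P$. Hence $Q(\xi^p)\not\equiv0$ forces $\xi^p\equiv\xi$. For almost all $\mathfrak p$, this means that the residue field is $\mathbb F_p$. This proves the first assertion.

The second follows by taking $A$ to be the Jacobian. Its $1$-forms are identified with those of the curve, compatibly with $C$. ∎

## 4. From differential forms to F-purity

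### 4.1. Residues in characteristic $p$

Let $V$ be a variety over a perfect field of characteristic $p\equiv1\pmod m$. Let $\sigma$ be a nonzero rational $m$-canonical form on $V$. Write $\sigma=u\,\xi^{\otimes m}$, with $\xi$ a rational form of top degree. For a rational function $h$, define
$$\varphi_\sigma(h)=C\big(h\,u^{(1-p)/m}\xi\big)/\xi.$$
In dimension zero, $C$ is the inverse of Frobenius.

The rule $C(b^p\xi)=b\,C(\xi)$ shows that $\varphi_\sigma$ is $p^{-1}$-linear and independent of $\xi$. It also gives
$$\varphi_{b^m\sigma}(h)=b^{-1}\varphi_\sigma(bh).\tag{5}$$

The following facts are standard. We include their short proofs.

**Lemma 4.1.**

(a) *If $V$ is normal and $\operatorname{div}\sigma=-mB$, then $\varphi_\sigma$ maps $\mathcal O_V((p-1)B)$ into $\mathcal O_V$.*

(b) *Let $y_1,\dots,y_n$ be étale coordinates near the generic point of a subvariety $Z$, with $Z$ defined there by $y_1=\dots=y_r=0$. Suppose that*
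$$\sigma=u\Big(\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_r}{y_r}\wedge dy_{r+1}\wedge\dots\wedge dy_n\Big)^{\otimes m},\qquad u\in\mathcal O_{V,Z}^\times.$$
*Let $\sigma_Z=u|_Z\,(dy_{r+1}\wedge\dots\wedge dy_n)^{\otimes m}$ be the residue. Then $\varphi_\sigma$ preserves $\mathcal O_{V,Z}$, and $\varphi_\sigma(h)|_Z=\varphi_{\sigma_Z}(h|_Z)$ for all $h\in\mathcal O_{V,Z}$.*

(c) *If $\sigma=\eta^{\otimes m}$ over a finite separable extension of the function field, then $C(h\eta)=\varphi_\sigma(h)\eta$.*

*Proof.* (a) It suffices to check this in codimension one. There we may take $\xi$ to generate the canonical sheaf. Then $u^{(1-p)/m}$ is an equation for $(p-1)B$, and $C$ preserves regular forms.

(b) Write $h\,u^{(1-p)/m}=\sum_{0\le\alpha_i<p}c_\alpha^py^\alpha$ with $c_\alpha\in\mathcal O_{V,Z}$. Then $\varphi_\sigma(h)=c_{(0,\dots,0,p-1,\dots,p-1)}$, where the index has $r$ zeros. Restricting the expansion to $Z$ gives the claim.

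(c) The operator $C$ commutes with separable extensions, so we may compute $\varphi_\sigma$ using $\xi=\eta$. ∎

### 4.2. A criterion in every dimension

Let $k$ be algebraically closed of characteristic zero. For a projective log resolution $\pi:Y\to X$ of an lc pair $(X,B)$, write $K_Y+B_Y=\pi^*(K_X+B)$. A *stratum* is an irreducible component of an intersection of components of $B_Y$ of coefficient $1$.

Consider the following condition on a pair $(X,\Delta)$ over $k$ at a closed point $o$.

**(∗)** Near $o$ there are an lc pair $(X,B)$ with $B\ge\Delta$, a log resolution $\pi$ of it, and a stratum $Z$ with $\dim Z\le1$ and $\pi(Z)=\{o\}$.

The reduction to a minimal stratum below is in the spirit of [FT].

**Proposition 4.2.** *If (∗) holds, then $(X,\Delta)$ is of dense sharply F-pure type at $o$.*

*Suppose also that $k=\overline{\mathbb Q}$, and fix $m_0\ge1$. Then, over a suitable number field of definition, there is a set of primes of degree one of positive lower density at which $p\equiv1\pmod{m_0}$ and the reduction is sharply F-pure at $o$ with $e=1$.*

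*Proof.* Choose $Z$ of minimal dimension. After shrinking $X$, choose a multiple $m$ of $m_0$ and a rational $m$-canonical form $\sigma$ with $\operatorname{div}_X\sigma=-mB$. Then $\operatorname{div}_Y\sigma=-mB_Y$. So $\sigma$ has the shape required in Lemma 4.1(b) along $Z$. Let $\sigma_Z$ be its residue.

Suppose that $Z$ is a curve. It is smooth and projective. Write $\operatorname{div}\sigma_Z=-m\sum b_qq$. Each nonzero $b_q$ is the coefficient of a component of $B_Y$ crossing $Z$ at $q$. By minimality of $Z$, all $b_q<1$.

Let $Z'\to Z$ be a smooth connected finite cover on which $\sigma_Z=\eta^{\otimes m}$ for a rational $1$-form $\eta$. At a point over $q$ of ramification index $r$,
$$\operatorname{ord}\eta=r(1-b_q)-1>-1.$$
So $\eta$ is a nonzero regular $1$-form on $Z'$.

Spread out all these data over a finitely generated subring $R\subset k$ containing $1/m$ and a primitive $m$-th root of unity. After localizing $R$, we may assume that the properties above hold in every fiber and that $Z'\to Z$ is separable in every fiber.

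Let $\mu\in\operatorname{Spec}R$ be a closed point with residue field $\mathbb F_p$. Then $p\equiv1\pmod m$. In the fiber over $\mu$, Lemma 4.1(a) gives a map
$$\varphi_\sigma:F_*\mathcal O_X((p-1)B)\to\mathcal O_X.$$
We have $\lceil(p-1)\Delta\rceil\le(p-1)B$. So the reduction is sharply F-pure at $o$, with $e=1$, provided that $\varphi_\sigma(1)$ does not vanish at $o$. Since $Z$ maps to $o$, Lemma 4.1(b) gives
$$\varphi_\sigma(1)(o)=\varphi_{\sigma_Z}(1).$$
If $Z$ is a point, the right side is nonzero. If $Z$ is a curve, it equals $C(\eta_\mu)/\eta_\mu$ by Lemma 4.1(c).

Now let $U\subset\operatorname{Spec}R$ be nonempty and open. Choose a closed point of $U_{\mathbb Q}$. Its residue field is a number field $K$, and it extends to a map $\operatorname{Spec}\mathcal O_K[1/a]\to U$ for some integer $a\geq 1$. Primes of $K$ of degree one map to points $\mu\in U$ with prime residue field.

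If $Z$ is a point, all of these primes give sharply F-pure reductions. If $Z$ is a curve, Corollary 3.3 applied to $(Z'_K,\eta_K)$ shows that a set of them of positive lower density does. This proves both assertions. ∎

### 4.3. Proof of Theorem B

**Lemma 4.3.** *Let $(X,\Delta)$ be lc. Condition (∗) holds if $\dim X=2$. It also holds if $\dim X=3$ and the pair is neither klt nor exceptional at $o$.*

*Proof.* Let $t\in\mathbb Q_{\ge0}$ be the log canonical threshold of $\mathfrak m_o$ with respect to $(X,\Delta)$. Choose an integer $r>t$ and a general linear combination $h$ of generators of $\mathfrak m_o^r$. Put
$$B=\Delta+\tfrac tr\operatorname{div}h.$$
By Bertini's theorem on a log resolution of $(X,\Delta,\mathfrak m_o)$, the pair $(X,B)$ is lc and has an lc place $E$ with center $\{o\}$. If $\dim X=2$, take $Z=E$.

Suppose that $\dim X=3$. Every lc place of $(X,\Delta)$ is one of $(X,B)$. By hypothesis, there is therefore an lc place $E'\ne E$ of $(X,B)$ whose center contains $o$. Take a log resolution $\pi$ on which both $E$ and $E'$ are divisors.

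By the Kollár–Shokurov connectedness theorem [KM, Theorem 5.48], the union of the components of $B_Y$ of coefficient $1$ is connected near $\pi^{-1}(o)$. So $E$ meets another such component. A component of their intersection is a one-dimensional stratum over $o$. ∎

Lemma 4.3 and Proposition 4.2 prove case 1 of Theorem B. They also prove case 2 when the pair is not klt at $o$. Klt pairs are of strongly F-regular type [Ta1], and hence of dense sharply F-pure type.

In case 3 it remains to treat exceptional points. Such a point is an isolated non-klt point of a three-dimensional lc variety, and these are of dense F-pure type by [FT]. ∎

## 5. Proof of Theorem A

### 5.1. Parts 1 and 2

Let $c=\operatorname{lct}_0(\mathfrak a)$. Choose an integer $r>c$ and a general $\mathbb Z$-linear combination $f$ of generators of $\mathfrak a^r$. Put $b=c/r$.

By Bertini's theorem, $(\mathbb A^n_{\overline{\mathbb Q}},b\operatorname{div}f)$ is lc near the origin. Every divisor computing $\operatorname{lct}_0(\mathfrak a)$ is an lc place of this pair. So Lemma 4.3 applies under the hypotheses of either part.

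By Proposition 4.2, there is a set of primes $p$ of positive lower density such that $b(p-1)\in\mathbb Z$ and the reduction is sharply F-pure at the origin with $e=1$.

Fix such a prime. Let $(O_p,\mathfrak m)$ be the local ring of $\mathbb A^n_{\mathbb F_p}$ at the origin. The module $\operatorname{Hom}(F_*O_p,O_p)$ is generated by
$$\Phi(h)=C(h\,dx_1\wedge\dots\wedge dx_n)/(dx_1\wedge\dots\wedge dx_n).$$
Sharp F-purity says that $h\mapsto\Phi(f^{b(p-1)}h)$ is surjective. Its $e$-th iterate, $h\mapsto\Phi^e(f^{b(p^e-1)}h)$, is then surjective too.

Since $\Phi^e(\mathfrak m^{[p^e]})\subseteq\mathfrak m$, we get $f^{b(p^e-1)}\notin\mathfrak m^{[p^e]}$. Hence
$$\mathfrak a_p^{\,c(p^e-1)}\not\subseteq\mathfrak m^{[p^e]}\qquad\text{for all }e.$$
Thus $\operatorname{fpt}(\mathfrak a_p)\ge c$. The reverse inequality holds for $p\gg0$ by [HY]. ∎

### 5.2. Part 3

All multiplier ideals $\mathcal J$ and test ideals $\tau$ are localized at the origin. Let $\lambda$ be a jumping number of $\mathfrak a$. We must find a set of primes of positive lower density for which $\tau(\mathfrak a_p^{s})\ne\tau(\mathfrak a_p^\lambda)$ for all $s<\lambda$.

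Choose an integer $r>\lambda$ and a general $f\in\mathfrak a^r$ as above. Then $\mathcal J(f^{s/r})=\mathcal J(\mathfrak a^s)$ for $s<r$ [La, Proposition 9.2.28]. Put $b=\lambda/r$, and choose a rational $b'<b$ sufficiently close to $b$. Then
$$J:=\mathcal J(f^b)\subsetneq J':=\mathcal J(f^{b'}).$$
For $p\gg0$ we have $\tau(\mathfrak a_p^\lambda)=J_p$ and $\tau(f_p^{b'})=J'_p$ by [HY]. Also $\tau(f_p^s)\subseteq\tau(\mathfrak a_p^{rs})$. It therefore suffices to prove
$$\tau(f_p^s)\not\subseteq J_p\qquad\text{for all }s<b.\tag{6}$$

Choose $m$ with $mb\in\mathbb Z$, and put $\sigma=f^{-mb}(dx_1\wedge dx_2)^{\otimes m}$. Fix a log resolution $Y$ of $f$. We work over a number field $K$ that contains the $m$-th roots of unity and over which all the data below are defined. We consider only primes of degree one, and we discard finitely many when needed.

Let $F$ run through the prime divisors on $Y$ whose image contains the origin. By the definition of multiplier ideals,
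$$h\in J'\iff\operatorname{ord}_F(h^m\sigma)\ge-m\ \text{ for all }F,$$
$$h\in J\iff\operatorname{ord}_F(h^m\sigma)>-m\ \text{ for all }F.$$
Choose $h_0\in J'\setminus J$ and such a divisor $E$ with $\operatorname{ord}_E(h_0^m\sigma)=-m$. Then $\operatorname{ord}_Eh\ge\operatorname{ord}_Eh_0$ for $h\in J'$, with strict inequality for $h\in J$. These inequalities persist modulo $\mathfrak p$.

*Case 1: $E$ is not contracted.* Let $a=\operatorname{ord}_Ef$, so that $\operatorname{ord}_Eh_0=ab-1$. At the generic point of the reduction of $E$, the ideal $\tau(f_p^s)$ has order $\lfloor as\rfloor$. For $s<b$ this is at most $ab-1$, which proves (6).

*Case 2: $E$ is contracted to the origin.* Put $\varphi=\varphi_\sigma=\Phi(f^{b(p-1)}\,\cdot\,)$. We have $\tau(f_p^s)=\Phi^e(f^{\lceil sp^e\rceil}O_p)$ for $e\gg0$ [BMS]. This formula gives $\varphi(\tau(f_p^s))=\tau(f_p^{(s+b(p-1))/p})$, and hence
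$$\varphi^e(J'_p)=\tau\big(f_p^{\,b-(b-b')/p^e}\big)\subseteq J'_p.\tag{7}$$

Take a smooth connected finite cover $E'\to E$ on which the residue of $h_0^m\sigma$ becomes $\eta^{\otimes m}$. For $h\in J'$, define a rational $1$-form on $E'$ by
$$\rho(h)=(h/h_0)|_E\cdot\eta.$$
Then $\rho(J)=0$, and $\rho(ah)=a(0)\rho(h)$ for $a$ in the local ring. So $U=\rho(J')$ is a nonzero finite-dimensional $K$-vector space.

If $\rho(h)\neq0$, then $\rho(h)^{\otimes m}$ is the pullback of the residue of $h^m\sigma$. That residue has poles of order at most $m$. So the forms in $U$ have at most simple poles.

Modulo $\mathfrak p$ we have $\rho(J'_p)=U_{\mathfrak p}$ and $\rho(J_p)=0$. By (5) and Lemma 4.1(b),(c),
$$\rho\circ\varphi=C\circ\rho.$$
By (7), the space $U_{\mathfrak p}$ is stable under $C$, and (6) holds whenever $C$ is not nilpotent on $U_{\mathfrak p}$.

Suppose that some form in $U$ has a pole. Its residue there is nonzero modulo almost every $\mathfrak p$. The Cartier operator takes residues to their $p$-th roots, so $C$ is not nilpotent on $U_{\mathfrak p}$.

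Otherwise $U\subseteq H^0(E',\Omega^1)=H^0(A,\Omega^1)$, where $A$ is the Jacobian of $E'$. Choose a basis $\eta_1,\dots,\eta_k$ of $U$ and vectors $v_j\in\operatorname{Lie}A$ with $\langle\eta_i,v_j\rangle=\delta_{ij}$. On $A^k$ put
$$\omega=\sum_i\operatorname{pr}_i^*\eta_i,\qquad v=(v_1,\dots,v_k).$$
Then $\langle\omega,v\rangle=k\ne0$. At primes of degree one, $C$ is linear and
$$\langle C\omega_{\mathfrak p},v_{\mathfrak p}\rangle=\operatorname{tr}(C\mid U_{\mathfrak p}).$$
By Corollary 3.3, this trace is nonzero for a set of primes of degree one of positive lower density. At those primes $C$ is not nilpotent on $U_{\mathfrak p}$, so (6) holds. ∎
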